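\documentclass{amsart}
\usepackage[hidelinks]{hyperref}
\usepackage{amssymb,bm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dist}{dist}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\lau}{K(\!(t)\!)}
\title[A dimension bound for iterated integrals on curves]{An exponential dimension bound for complex and $p$-adic iterated integrals on curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
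\begin{document}
\begin{abstract}
 We prove that the iterated integrals of length at most $k$ between two distinct algebraic points of an affine hyperbolic curve span a vector space whose dimension grows exponentially in $k$.
 This holds in every genus, along every complex path, and for Coleman integrals inside a $p$-adic residue disc.
 Unlike the classical theorems on $G$-functions, the result does not require the two points to be close in terms of $k$ or of their heights.
\end{abstract}
\maketitle

\section{Introduction}
Let $K$ be a number field embedded in a field $\K$, which is either $\C$ or a finite extension of $\Q_p$, with the usual absolute value.
Let $X$ be a smooth, geometrically connected affine curve over $K$, with smooth compactification $\bar X$.
Write $\cA$ for the ring of series in $\K[[z]]$ whose radius of convergence is at least $1$.
A \emph{path} $\gamma$ on $X$ consists of a $K$-algebra homomorphism $\cO(X)\to\cA$ and an element $\beta\in\K$ with $|\beta|<1$.
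Evaluation at $z=0$ and at $z=\beta$ gives its \emph{endpoints} $a,b\in X(\K)$.
For regular differential forms $\eta_1,\dots,\eta_r\in\Omega(X)$, the \emph{iterated integral} along $\gamma$ is
\[
 \int_\gamma\eta_1\dotsm\eta_r=f_r(\beta)\in\K,
\]
where $f_0=1$ and $f_i\in\cA$ is determined by $df_i=f_{i-1}\eta_i$ and $f_i(0)=0$.

Put $\rho=\dim_KH^1_{\mathrm{dR}}(X)$, so that $X$ is hyperbolic exactly when $\rho\ge2$.
If $X$ is hyperbolic and $\K=\C$, then the unit disc is the universal cover of $X(\C)$, and we obtain Chen's iterated integrals~\cite{Chen} along all continuous paths.
If $\K$ is $p$-adic, then any two points in the same residue disc of a smooth model are joined by a path.
In that case we obtain Coleman's integrals~\cite{Col}, which are the coordinates of the unipotent Albanese map~\cite{Kim}.

We study the $K$-linear span $Z_k\subset\K$ of the iterated integrals along $\gamma$ of length $r\le k$.
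Fix forms $\omega_1,\dots,\omega_\rho$ that represent a basis of $H^1_{\mathrm{dR}}(X)$.
Integration by parts shows that the integrals of words in these forms already span $Z_k$, whence
\[
 \dim_KZ_k\le1+\rho+\dots+\rho^k.
\]
The question is whether the dimension really does grow exponentially.
Call $\gamma$ \emph{essential} if $a\ne b$, or if $\K=\C$ and $\gamma$ is a loop whose class in $H_1(\bar X(\C),\Z)$ is nonzero.

\begin{thm}[Main Theorem]\label{thm:main}
 Suppose that $\rho\ge2$, and let $\gamma$ be an essential path with endpoints in $X(K)$.
 Then there is a constant $c>0$ such that
 \[
  \dim_KZ_k\ge c\,\frac{\rho^{k/3}}{k^{2/3}}
 \]
 for all $k\ge1$.
\end{thm}

\begin{rem}
 If $\rho\le1$, then $\dim_KZ_k\le k+1$.
 For essential paths with algebraic endpoints, the growth is therefore exponential if and only if $X$ is hyperbolic.
 The theorem determines the exponent only up to a factor of $3$.
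 It does not cover projective curves, tangential base points, or Coleman integrals between different residue discs.
\end{rem}

\begin{ex}
 The points $(-2,3)$ and $(8,23)$ of $y^2=x^3+17$ are congruent modulo $5$.
 Hence the $5$-adic iterated integrals of $dx/y$ and $x\,dx/y$ between them, of length at most $k$, include at least $c\,2^{k/3}k^{-2/3}$ numbers that are linearly independent over $\Q$.
 For the $3$-adic integrals from $(0,1)$ to $(3,1)$ on $y^2=x^5-81x+1$, we have $\rho=4$ and the bound is $c\,4^{k/3}k^{-2/3}$.
\end{ex}

The shuffle product gives $Z_iZ_j\subset Z_{i+j}$, and Theorem~\ref{thm:main} shows that exponentially many integrals remain independent modulo products:
\begin{cor}
 Under the assumptions of Theorem~\ref{thm:main}, let $n_k$ be the dimension of $Z_k/(Z_{k-1}+\sum_{0<i<k}Z_iZ_{k-i})$.
 Then $\limsup_{k\to\infty}n_k^{1/k}\ge\rho^{1/3}$.
\end{cor}

Indeed, the series $\sum_k(\dim_KZ_k)T^k$ has radius of convergence at most $\rho^{-1/3}<1$, and it is majorized coefficientwise by $(1-T)^{-1}\prod_{k\ge1}(1-T^k)^{-n_k}$.

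Grothendieck's period conjecture~\cite{And} and its $p$-adic analogues~\cite{AF,Yam} predict that all linear relations among these numbers are of geometric origin.
The earlier unconditional lower bounds for $\dim_KZ_k$ known to us are polynomial in $k$.
They are obtained by taking products of single integrals, for which transcendence theorems are available~\cite{Ber,Chu,FP,HW}.
Bombieri's theorem on $G$-functions~\cite{Bom} and Kawashima's criterion for multiple polylogarithms~\cite{Kaw} give full linear independence, but they need the endpoints to be very close in terms of $k$, so that for a fixed path they apply to finitely many $k$.
At a fixed complex point, Fischler and Rivoal~\cite{FR} proved a lower bound of order $\log k$ for repeated integrals of a $G$-function, and Fischler~\cite{Fis} proved one of order $\sqrt{k/\log k}$ for the polylogarithms.

In December 2026, a general theorem on algebraic relations among complex periods was announced~\cite{OAI}, as was the period conjecture for mixed Tate motives over number fields~\cite{Goe}.
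If confirmed, the latter reduces the complex case of genus zero to a motivic computation, and the former may bear on the other complex cases.
We know these preprints only at second hand (see \cite{Xia}) and do not use them, and we know of no $p$-adic counterpart.

Our proof estimates the minors of a matrix of moments.
Such matrices were applied to irrationality by Zudilin~\cite{Zud}, and recently by Fauzan to $\zeta(5)$ (see \cite{FLSZ}).
Functional equations are used to find nonzero Hankel minors in \cite{Dav,FLSZ}.
Our nonvanishing argument is a form of Shidlovskii's lemma~\cite{Shi} with several solutions, in the manner of Bertrand and Beukers~\cite{BB}.
The idea of letting the number of solutions be comparable to the rank of the system appears in \cite{Fis}.

\section{Proof of the main theorem}
The assumptions of Theorem~\ref{thm:main} are in force throughout this section.

\subsection{Splitting of the length}
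For $w\ge0$, let $m_w=1+\rho+\dots+\rho^w$.
We shall deduce the theorem from the following statement:
\begin{prop}\label{prop:split}
 There is a constant $c>0$ such that, for all $w,w'\ge0$ and $k=w+w'+1$,
 \[
  \dim_KZ_k\ge\min\Bigl\{\frac{m_{w'}}{m_w},\frac{c\,m_w}{k}\Bigr\}.
 \]
\end{prop}

Given $k\ge1$, choose $w$ with $\rho^w\le(k\rho^k)^{1/3}<\rho^{w+1}$.
Then $0\le w\le k-1$.
Since $\rho^w\le m_w\le2\rho^w$, the two terms in the minimum are at least $\frac12\rho^{k/3-1}k^{-2/3}$ and $c\rho^{k/3-1}k^{-2/3}$, respectively.
Thus Proposition~\ref{prop:split} implies Theorem~\ref{thm:main}.

Passing to finite extensions of $K$ and $\K$ cannot increase $\dim_KZ_k$, so we may assume that $\bar X\setminus X$ contains a $K$-rational point $\infty$.
From now on we fix $w$ and $w'$, and write
\[
 k=w+w'+1,\qquad m=m_w,\qquad m'=m_{w'},\qquad D=\dim_KZ_k.
\]
We assume that
\begin{equation}\label{eq:assumption}
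 Dm<m',
\end{equation}
and we have to show that $D\ge cm/k$.
An auxiliary integer $n$ will tend to infinity.
The constants $c_0,c_1,\dotsc$ and $\theta$ are independent of $w$, $w'$, and $n$.
Implied constants, and the meaning of ``large $n$'', may depend on everything except $n$.

\subsection{Expansions at infinity}
Let $R=\cO(\bar X\setminus\{\infty\})$ and $\Omega_R=\Omega(\bar X\setminus\{\infty\})$.
Let $L_n\subset R$ and $\Omega_n\subset\Omega_R$ be the subspaces of elements with a pole of order at most $n$ at $\infty$.
Choose a nonconstant $x\in R$, and let $e$ be the order of its pole.
After scaling $x$, we can identify the completion of $K(X)$ at $\infty$ with $\lau$ in such a way that $x=t^{-e}$.
The symbols $\ord$ and $\Res$ refer to $t=0$.

For each residue class modulo $e$, choose an element of $R$ whose pole order lies in that class and is as small as possible.
Call these elements $\varphi_1,\dots,\varphi_e$, and choose $\psi_1,\dots,\psi_e\in\Omega_R$ in the same way.
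The elements $x^j\varphi_i$ that lie in $L_n$ form a basis of $L_n$, and the elements $x^j\psi_i$ that lie in $\Omega_n$ form a basis of $\Omega_n$.
We always use these bases.
Both spaces have dimension $n+O(1)$.

\begin{lem}\label{lem:duality}
 \begin{enumerate}
  \item If $F\in\lau$ satisfies $\Res(F\eta)=0$ for all $\eta\in\Omega_n$, then $F\in R+t^nK[[t]]$.
  \item Every linear form on $\Omega_R$ is given by $\eta\mapsto\Res(F\eta)$ for some $F\in\lau$.
  \item Let $E$ be an effective divisor on $\bar X\setminus\{\infty\}$.
   If $C\in\lau\,dt$ satisfies $\Res(\varphi C)=0$ for all $\varphi\in R$ vanishing on $E$, then $C$ is a rational form on $\bar X$ whose poles away from $\infty$ are bounded by $E$.
 \end{enumerate}
\end{lem}

\begin{proof}
 By Serre duality~\cite[Chapter~II]{Ser}, the residue pairing identifies
 \[
  H^1(\bar X,\cO(-n\infty))=\lau/(R+t^nK[[t]])
 \]
 with the dual of $\Omega_n$.
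 This gives (1).
 For (2), let $F_n$ represent the restriction of the linear form to $\Omega_n$.
 By (1) we can arrange that $F_{n+1}-F_n\in t^nK[[t]]$, and we take the limit.
 For (3), the same duality shows that for every $n$ the form $C$ is congruent modulo $t^nK[[t]]\,dt$ to a rational form of the required kind.
 A nonzero form of that kind has bounded order at $\infty$, so the rational form is independent of $n$ for large $n$.
\end{proof}

\subsection{A differential equation for the moments}
Let $I$ and $J$ be the sets of words in the letters $1,\dots,\rho$ of length at most $w$ and $w'$, respectively.
Define a column vector $h=(h_u)_{u\in I}$ and a row vector $g=(g_v)_{v\in J}$ over $\cA$ by $h_\emptyset=g_\emptyset=1$ and
\[
 dh_{ui}=h_u\omega_i,\quad h_{ui}(0)=0,\qquad dg_{iv}=-g_v\omega_i,\quad g_{iv}(\beta)=0.
\]
Matrices will act on row vectors from the right, and $\bm e_u$ and $\bm e_v$ denote standard basis vectors.
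Let $A_i$ send $\bm e_{ui}$ to $\bm e_u$ and kill $\bm e_u$ whenever $u$ does not end in $i$.
Let $B_i$ send $\bm e_v$ to $\bm e_{iv}$, or to zero if $v$ has length $w'$.
With $A=\sum_iA_i\omega_i$ and $B=\sum_iB_i\omega_i$, we have
\begin{equation}\label{eq:hg}
 dh=Ah,\qquad dg=-gB.
\end{equation}
The row of $A$ and the column of $B$ indexed by $\emptyset$ are zero.

For $\eta\in\Omega(X)$, repeated integration by parts gives
\[
 \int_0^\beta h_ug_v\eta=\int_\gamma\omega_{u_1}\dotsm\omega_{u_r}\,\eta\,\omega_{v_1}\dotsm\omega_{v_s}\in Z_k,
\]
where $u=u_1\dotsm u_r\in I$ and $v=v_1\dotsm v_s\in J$.
By Lemma~\ref{lem:duality}~(2), there is an $I\times J$ matrix $M$ with entries in $Z_k\otimes_K\lau$ such that
\begin{equation}\label{eq:M}
 \Res(M\eta)=\int_0^\beta hg\,\eta\qquad(\eta\in\Omega_R).
\end{equation}

Let $X^\circ=X\setminus\{a,b\}$.
Extend $\omega_1,\dots,\omega_\rho$ to forms $\omega_1,\dots,\omega_{\rho'}$ representing a basis of $H^1_{\mathrm{dR}}(X^\circ)$, and put $A_j=0$ and $B_j=0$ for $j>\rho$.
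No nontrivial $K$-linear combination of the $\omega_j$ is the differential of a rational function.
The next lemma uses the usual normalization of a unipotent connection on an affine curve (cf.\ \cite{Kim}).

\begin{lem}\label{lem:ode}
 We can write $M=F+G$, where $G$ has entries in $Z_k\otimes_K\cO(X^\circ)$ and
 \[
  dF=AF-FB+\sum_{j=1}^{\rho'}C_j\omega_j
 \]
 for some matrices $C_j$ over $Z_k$.
 Moreover, $(C_j)_{\emptyset,\emptyset}\ne0$ for at least one $j$.
\end{lem}

\begin{proof}
 Put $C=dM-AM+MB$.
 Choose an effective divisor $E$ supported on $\bar X\setminus(X^\circ\cup\{\infty\})$ so large that every $\varphi\in R$ vanishing on $E$ satisfies $\varphi(a)=\varphi(b)=0$ and $\varphi\omega_i\in\Omega_R$ for all $i\le\rho$.
 For such $\varphi$, the identity $\Res(\varphi\,dM)=-\Res(M\,d\varphi)$, together with \eqref{eq:hg} and \eqref{eq:M}, gives
 \[
  \Res(\varphi C)=-\int_0^\beta d(\varphi hg)=0.
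 \]
 By Lemma~\ref{lem:duality}~(3), the entries of $C$ lie in $Z_k\otimes_K\Omega(X^\circ)$.

 Replacing $M$ by $M-G$ changes $C$ into $C-dG+AG-GB$.
 The $(u,v)$ entry of $AG-GB$ involves only entries of $G$ indexed by pairs of smaller total length.
 We can therefore choose the entries of $G$, by induction on the total length, so that the new matrix has the form $\sum_jC_j\omega_j$.

 Suppose that $(C_j)_{\emptyset,\emptyset}=0$ for all $j$.
 Then $dF_{\emptyset,\emptyset}=0$, and so $M_{\emptyset,\emptyset}\in Z_k\otimes_KK(X)$.
 By \eqref{eq:M} we have $\Res(\varphi\,dM_{\emptyset,\emptyset})=\varphi(a)-\varphi(b)$ for all $\varphi\in R$.
 Hence $dM_{\emptyset,\emptyset}$ has at most simple poles away from $\infty$, by Lemma~\ref{lem:duality}~(3).
 An exact form has no simple pole, so $M_{\emptyset,\emptyset}\in Z_k\otimes_KR$.
 The residue theorem now gives $\int_\gamma\eta=0$ for all $\eta\in\Omega_R$.
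 This is impossible for an essential path.
 If $a\ne b$, take $\eta=d\varphi$ with $\varphi(a)\ne\varphi(b)$; if $\gamma$ is a loop with nonzero homology class, then some holomorphic form on $\bar X$ has a nonzero period along it.
\end{proof}

Fix a basis $\xi_1,\dots,\xi_D$ of $Z_k$.
Write $M=\sum_i\xi_iM^{(i)}$ with $M^{(i)}$ over $\lau$, and let $\bm M$ be the $Dm\times m'$ matrix obtained by stacking $M^{(1)},\dots,M^{(D)}$ vertically.
Define $\bm F$, $\bm G$, and $\bm C_j$ in the same way, and let $\bm A_j$ be the block diagonal matrix with $D$ blocks $A_j$.
Setting
\[
 \Pi=\begin{pmatrix}\bm F\\1_{m'}\end{pmatrix},\qquad
 \Theta_j=\begin{pmatrix}\bm A_j&\bm C_j\\0&B_j\end{pmatrix},\qquad
 \Theta=\sum_{j=1}^{\rho'}\Theta_j\omega_j,
\]
we can restate Lemma~\ref{lem:ode} as
\begin{equation}\label{eq:Pi}
 d\Pi=\Theta\Pi-\Pi B.
\end{equation}
The matrices $\Theta_j$ have entries in $K$.
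They are all strictly upper triangular if the first $Dm$ coordinates are ordered by decreasing word length and the last $m'$ by increasing word length.

\begin{defn}
 Let $\Phi_n\colon L_n^{Dm}\to\operatorname{Hom}_K(\Omega_n,K^{m'})$ be the $K$-linear map given by
 \[
  \Phi_n(f)(\eta)=\Res(f\bm M\eta).
 \]
 We use the same symbol for its matrix and for its extension of scalars to $\K$.
\end{defn}

For a row vector $y$ of size $m$, write $\xi\otimes y=(\xi_1y,\dots,\xi_Dy)$.
By \eqref{eq:M},
\begin{equation}\label{eq:true}
 \Phi_n(\xi\otimes y)(\eta)=\int_0^\beta(yh)\,g\,\eta\qquad\bigl(y\in(\K\otimes_KL_n)^m\bigr).
\end{equation}
Note that $yh$ is a single power series, so that all $m'$ components of \eqref{eq:true} are small as soon as this one series is small.

\subsection{The kernel of \texorpdfstring{$\Phi_n$}{Phi}}
We now show that the vectors $\xi\otimes y$ stay away from the kernel of $\Phi_n$, uniformly in $n$.
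Call a subspace $N\subset K^{Dm+m'}$ \emph{stable} if $N\Theta_j\subset N$ for all $j$.
For $\mu\in K(X)^{Dm+m'}$, put
\[
 \nabla\mu=(d\mu+\mu\Theta)/dx.
\]

\begin{lem}\label{lem:constant}
 Every $K(X)$-subspace of $K(X)^{Dm+m'}$ that is preserved by $\nabla$ is spanned by a stable subspace.
\end{lem}

\begin{proof}
 Let $s\ge1$ be its dimension, and let $\pi$ be a generator of its $s$th exterior power.
 Then $d\pi+\pi\Theta^{(s)}=\alpha\pi$ for a rational form $\alpha$.
 Here $\Theta^{(s)}$, the matrix induced by $\Theta$, is strictly upper triangular, and its entries are $K$-linear combinations of the $\omega_j$.
 Scale $\pi$ so that its first nonzero coordinate is $1$.
 Comparing that coordinate on both sides gives $\alpha=0$.
 If all coordinates before the $l$th are constant, then $d\pi_l$ is a $K$-linear combination of the $\omega_j$, and hence is zero.
 Thus $\pi$ is constant, and the given space is spanned by a subspace $N\subset K^{Dm+m'}$.
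 Since the $\omega_j$ are linearly independent over $K$, invariance under $\nabla$ means that $N$ is stable.
\end{proof}

For a stable subspace $N$, let $\rk(N)$ be the dimension of the $\lau$-span of $N\Pi$.
As in the construction of a Harder--Narasimhan filtration, consider the stable subspaces that maximize $\dim N-2\rk(N)$, and let $N_0$ be one of largest dimension among them.
Let $U\subset K^{Dm}$ be the projection of $N_0$ to the first $Dm$ coordinates.
Neither $N_0$ nor $U$ depends on $n$.

\begin{lem}\label{lem:transversal}
 If $y\in\K^m$ and $\xi\otimes y\in\K\otimes_KU$, then $y=0$.
\end{lem}

\begin{proof}
 Suppose that $(\xi\otimes y,Q)\in\K\otimes_KN_0$ with $y\ne0$.
 We have
 \[
  (\xi\otimes y,Q)\Theta_j=(\xi\otimes yA_j,\;yC_j+QB_j).
 \]
 Let $u$ be a longest word with $y_u\ne0$.
 Applying the matrices $\Theta_i$ that remove the letters of $u$ one at a time, and dividing by $y_u$, we may assume that $y=\bm e_\emptyset$.
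 Now apply $\Theta_j$, where $(C_j)_{\emptyset,\emptyset}\ne0$.
 The result is a vector $(0,Q')$ with $Q'_\emptyset\ne0$.

 Identify $\K^{m'}$ with the free associative algebra on $\rho$ letters modulo the words of length greater than $w'$.
 Then $B_1,\dots,B_\rho$ act as left multiplication by the letters, and $Q'$ is a unit.
 Hence $N_0$ contains $0\oplus K^{m'}$, and $\rk(N_0)=m'$.
 By \eqref{eq:assumption},
 \[
  \dim N_0-2\rk(N_0)\le Dm-m'<0.
 \]
 This contradicts the choice of $N_0$, because the zero subspace is stable.
\end{proof}

\begin{prop}\label{prop:kernel}
 For large $n$, we have $\ker\Phi_n\subset U\otimes_KL_n$.
\end{prop}

\begin{proof}
 Fix a matrix $\Lambda$ over $\lau$ with $m'$ rows whose left kernel is the span of $N_0\Pi$.
 The minors of $\Pi\Lambda$, of all sizes, span a finite-dimensional $K$-subspace $\mathcal V$ of $\lau$.
 The orders of the nonzero elements of $\mathcal V$ are therefore bounded.

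 Let $f\in\ker\Phi_n$.
 By Lemma~\ref{lem:duality}~(1), there is $Q\in R^{m'}$ with $\ord(f\bm M+Q)\ge n$.
 The vector $\mu=(f,Q+f\bm G)$ then satisfies $\ord(\mu\Pi)\ge n$.
 Its poles are bounded by $n\infty+E_1$, where $E_1$ is a divisor independent of $n$ and $f$.
 By Lemma~\ref{lem:constant}, the $K(X)$-span of $N_0$ and of all $\nabla^j\mu$ is spanned by a stable subspace $N\supset N_0$.
 It suffices to prove that $N=N_0$.

 Suppose not, and put
 \[
  s=\dim N-\dim N_0\ge1,\qquad q=\rk(N)-\rk(N_0)\le s.
 \]
 The choice of $N_0$ gives $2q>s$.
 Let $b_1,\dots,b_s$ be a basis of a complement of $N_0$ in $N$, and write
 \[
  \nabla^{j-1}\mu\equiv\sum_{l=1}^sP_{jl}b_l\pmod{K(X)\otimes_KN_0}\qquad(1\le j\le s).
 \]
 The vectors $\mu,\dots,\nabla^{s-1}\mu$ form a basis of the quotient, so the matrix $P=(P_{jl})$ has nonzero determinant.
 Since $s\le Dm+m'$, the poles of these vectors, and hence of the $P_{jl}$, are bounded by $n\infty+E_2$ with $E_2$ independent of $n$ and $f$.
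 Thus $\det P$ has a bounded number of poles away from $\infty$, counted with multiplicity, and so
 \begin{equation}\label{eq:upperord}
  \ord\det P\le O(1).
 \end{equation}

 The matrix with rows $b_l\Pi\Lambda$ has rank $q$.
 After reordering the $b_l$, choose $q$ of its columns whose first $q$ rows have nonzero determinant $\delta$.
 By the Cauchy--Binet formula, $\delta\in\mathcal V$, so $\ord\delta=O(1)$.
 Append the last $s-q$ standard basis columns to these $q$ columns to obtain an $s\times s$ matrix $S$ with $\det S=\delta$.

 It follows from \eqref{eq:Pi} that
 \[
  (\nabla\mu)\Pi=\bigl(d(\mu\Pi)+\mu\Pi B\bigr)/dx,
 \]
 and iterating gives $\ord((\nabla^{j-1}\mu)\Pi)\ge n-O(1)$ for $j\le s$.
 Because $N_0\Pi\Lambda=0$, the entries in the first $q$ columns of $PS$ are entries of the vectors $(\nabla^{j-1}\mu)\Pi\Lambda$, so they have order at least $n-O(1)$.
 The remaining entries of $PS$ are entries of $P$, and have order at least $-n-O(1)$.
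 Therefore
 \[
  \ord\det P\ge qn-(s-q)n-O(1)\ge n-O(1),
 \]
 which contradicts \eqref{eq:upperord} for large $n$.
\end{proof}

\subsection{A lower bound for the minors of \texorpdfstring{$\Phi_n$}{Phi}}
Let $\ell_l$ be the least common multiple of $1,\dots,l$, with $\ell_l=1$ for $l\le0$.
Recall that $\ell_l\le3^l$ for $l\ge0$.
Given a positive integer $c_0$, let $\cG_j$ be the set of series $\sum_la_lt^l\in\lau$ with the following two properties:
\begin{itemize}
 \item for every embedding $\sigma\colon K\to\C$, the series $\sum_l\sigma(a_l)t^l$ converges for $0<|t|<1/c_0$;
 \item there is a positive integer $l_0$ such that $l_0c_0^l\ell_{l+l_0}^ja_l$ is an algebraic integer for all $l$.
\end{itemize}
The sets $\cG_j$ form an increasing sequence of $K$-vector spaces, with $\cG_0\cG_j\subset\cG_j$.
If $f\in\lau$ and $df/dt\in\cG_j$, then $f\in\cG_{j+1}$.

The algebra $\cO(X^\circ)$ is finitely generated, and so is the module $\Omega(X^\circ)$.
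By Eisenstein's theorem on algebraic power series, we can fix $c_0$, independently of $w$ and $w'$, so that $\cO(X^\circ)\subset\cG_0$ and $\Omega(X^\circ)\subset\cG_0\,dt$.

\begin{lem}\label{lem:arithmetic}
 There is a constant $c_1$ such that, for large $n$, the entries of $\Phi_n$ have absolute value at most $\exp(c_1kn)$ in $\K$, and every nonzero $s\times s$ minor $\Delta$ of $\Phi_n$ satisfies
 \[
  |\Delta|\ge\exp(-c_1kns).
 \]
\end{lem}

\begin{proof}
 By Lemma~\ref{lem:ode} and induction on the total length, the entries of $\bm F$ indexed by words of total length $j$ lie in $\cG_{j+1}$.
 Hence all entries of $\bm M=\bm F+\bm G$ lie in $\cG_k$.
 The entries of $\Phi_n$ are entries of the matrices
 \[
  \Res(x^j\varphi_i\bm M\psi_{i'})=[t^{ej-1}]\bigl(\varphi_i\bm M\psi_{i'}/dt\bigr)\qquad(ej\le2n+O(1)).
 \]
 They are thus coefficients of index at most $2n+O(1)$ in finitely many fixed series belonging to $\cG_k$.
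 Consequently they have a common denominator $\delta_n=O((3^kc_0)^{2n})$ in $\Z_{\ge1}$, and all their complex conjugates are $O((2c_0)^{2n})$.

 Put $H=(6c_0^2)^{3kn}$.
 For large $n$, both $\delta_n$ and the absolute values of the entries in $\K$ are at most $H$.
 Since $s=O(n)$, the algebraic integer $\delta_n^s\Delta$ has all its conjugates bounded by $H^s$.
 Its norm is a nonzero integer, so $|\delta_n^s\Delta|\ge H^{-[K:\Q]s}$ in $\K$.
 Hence $|\Delta|\ge H^{-([K:\Q]+1)s}$, and we can take $c_1=3([K:\Q]+1)\log(6c_0^2)$.
\end{proof}

\subsection{An upper bound for the minors of \texorpdfstring{$\Phi_n$}{Phi}}
We give coordinate spaces over $\K$ the Hermitian norm if $\K=\C$, and the maximum norm otherwise.
In the latter case, an orthonormal basis means a basis of the unit ball over the ring of integers of $\K$.

\begin{lem}\label{lem:minor}
 Let $\Phi$ be a linear map between coordinate spaces over $\K$, of rank $s$ and operator norm at most $H$.
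 Let $W$ be a subspace of dimension $\nu$ such that $W\cap\ker\Phi=0$ and
 \[
  \|\Phi(f)\|\le\varepsilon H\dist(f,\ker\Phi)\qquad(f\in W).
 \]
 Then every $s\times s$ minor of $\Phi$ has absolute value at most $\varepsilon^\nu H^s$.
\end{lem}

\begin{proof}
 The quotient by $\ker\Phi$, with the quotient norm, has an orthonormal basis $f_1,\dots,f_s$ whose first $\nu$ vectors span the image of $W$.
 In this quotient, the exterior product of any $s$ standard basis vectors equals $\lambda f_1\wedge\dots\wedge f_s$ with $|\lambda|\le1$.
 By Hadamard's inequality, every $s\times s$ minor is therefore bounded by $\prod_i\|\Phi(f_i)\|\le\varepsilon^\nu H^s$.
\end{proof}

Write $d_n=m\dim L_n=mn+O(1)$ and $T_n=\lfloor d_n/2\rfloor$.
Let $Y_n$ be the space of all $y\in(\K\otimes_KL_n)^m$ for which the series $yh\in\cA$ is divisible by $z^{T_n}$.
Then $\dim Y_n\ge d_n/2$.

\begin{lem}\label{lem:analytic}
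 There are constants $c_2>0$ and $0<\theta<1$ such that, for large $n$,
 \[
  \|\Phi_n(\xi\otimes y)\|\le\exp(c_2n)\,\theta^{T_n}\|y\|\qquad(y\in Y_n).
 \]
\end{lem}

\begin{proof}
 Choose $r$ and $\theta$ with $|\beta|<r<1$ and $|\beta|/r<\theta<1$.
 For $f=\sum_lf_lz^l\in\cA$, put $\|f\|_r=\sum_l|f_l|r^l$.
 This norm is finite and submultiplicative.
 Let $\eta$ be an element of our basis of $\Omega_n$, let $v\in J$, and set $f=(yh)g_v\eta/dz$.
 Then $f_l=0$ for $l<T_n$, and
 \[
  \|f\|_r=O\bigl(n\max\{1,\|x\|_r\}^{2n}\|y\|\bigr).
 \]
 In both the complex and the $p$-adic case we have $|1/(l+1)|\le l+1$, so
 \[
  \biggl|\int_0^\beta f\,dz\biggr|\le\|f\|_r\sum_{l\ge T_n}(l+1)\Bigl(\frac{|\beta|}{r}\Bigr)^l=O\bigl(\theta^{T_n}\|f\|_r\bigr).
 \]
 By \eqref{eq:true}, these integrals are the $O(n)$ coordinates of $\Phi_n(\xi\otimes y)$.
 We can thus take $c_2=1+2\log\max\{1,\|x\|_r\}$.
\end{proof}

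\begin{proof}[Proof of Proposition~\ref{prop:split}]
 By Lemma~\ref{lem:transversal}, the function $y\mapsto\dist(\xi\otimes y,\K\otimes_KU)$ is a norm on $\K^m$.
 It is therefore at least $\kappa\|y\|$ for some $\kappa>0$ independent of $n$.
 Apply this to the coefficient of each basis element of $L_n$, and use Proposition~\ref{prop:kernel}.
 For large $n$, we find that
 \[
  \dist(\xi\otimes y,\ker\Phi_n)\ge\kappa\|y\|\qquad\bigl(y\in(\K\otimes_KL_n)^m\bigr).
 \]

 Let $c_3=1+\max\{c_1,c_2\}$, and let $s\le Dd_n$ be the rank of $\Phi_n$.
 By Lemmas~\ref{lem:arithmetic} and \ref{lem:analytic}, for large $n$ the hypotheses of Lemma~\ref{lem:minor} hold with
 \[
  W=\xi\otimes Y_n,\qquad H=\exp(c_3kn),\qquad\varepsilon=\theta^{T_n}.
 \]
 A nonzero $s\times s$ minor $\Delta$ of $\Phi_n$ therefore satisfies
 \[
  \exp(-c_1kns)\le|\Delta|\le\theta^{T_nd_n/2}\exp(c_3kns).
 \]
 Taking logarithms and using $s\le Dd_n$, we obtain
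 \[
  \frac{T_n}{2}\log\frac1\theta\le(c_1+c_3)knD.
 \]
 Since $T_n/n\to m/2$ as $n\to\infty$, this yields
 \[
  D\ge\frac{\log(1/\theta)}{4(c_1+c_3)}\cdot\frac mk,
 \]
 and the first factor is independent of $w$ and $w'$.
\end{proof}

\end{document}
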